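\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Leb}{Leb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{condition}{Condition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}

\begin{document}

\title{Thermodynamic formalism for the Weil--Petersson geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

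\begin{abstract}
The Weil--Petersson geodesic flow on moduli space is incomplete and has infinite topological entropy. We show that, in every dimension, $q$ times its geometric potential has finite pressure if and only if $q>2/5$. These potentials and their H\"older perturbations have at most one equilibrium state among all invariant probability measures. One exists under a strong positive recurrence condition, which is automatic in complex dimension one. We also prove Ruelle's inequality for every invariant measure and show that Liouville measure is the only measure of finite entropy attaining equality.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Overview}

The geodesic flow of a closed negatively curved manifold has a unique equilibrium state for each H\"older potential. This fact is the starting point for most of its ergodic theory. The Weil--Petersson (WP) metric on the moduli space of Riemann surfaces is also negatively curved, and Burns, Masur and Wilkinson proved that its geodesic flow is ergodic for Liouville measure \cite{BMW}. However, the metric is incomplete, and Brock, Masur and Minsky showed that the flow has infinite topological entropy \cite{BMM2}. Every bounded potential therefore has infinite pressure.

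This leaves open which potentials have finite pressure and whether their equilibrium states are unique. We answer both questions for the multiples of the geometric potential $\ph^u$ and their perturbations. In summary:
\begin{quote}
\emph{On every moduli space, $q\ph^u$ has finite pressure exactly when $q>2/5$. In this range, $q\ph^u$ plus a bounded H\"older function has at most one equilibrium state, and has one if it is strongly positively recurrent.}
\end{quote}
The threshold has a simple source. A geodesic that twists $n$ times around a short curve comes within about $n^{-1/2}$ of the boundary, and its unstable Jacobian grows by a factor of about $n^{5/2}$. Finiteness of the pressure then reflects convergence of $\sum n^{-5q/2}$.

\subsubsection*{Relationship to previous work}
The literature is discussed in \S\ref{sec:previous}. Three features of the flow keep it outside the existing theories.

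\smallskip
\textsc{Entropy in bounded time.}
Infinitely many homotopy classes of geodesic segments have bounded length. In \S\ref{sec:riccati} and \S\ref{sec:counting} we compare both the number of classes and the unstable Jacobian with a single function $\Theta$, and obtain the sharp constant in each comparison.

\smallskip
\textsc{Measures near the boundary.}
Pesin theory with singularities applies to measures whose orbits approach the singular set subexponentially. We do not assume this property. We show that it holds for every ergodic measure that integrates $\ph^u$.

\smallskip
\textsc{Non-uniform distortion.}
Curvature tends to $-\infty$ at the boundary, and also to $0$ when the complex dimension exceeds one. We obtain the Bowen property only on sets that depend on the measure. Our uniqueness proof needs no more than this, and uses neither a Gibbs measure nor a symbolic coding.

\subsection{Potentials and pressure}

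Let $\TT$ be the Teichm\"uller space of a surface of finite type, with complex dimension $d\ge1$, complex structure $J$ and the WP metric. Let $\Gamma$ be the level three subgroup of the mapping class group. It acts freely, and we put $M=\TT/\Gamma$. Let $X\subset T^1M$ be the set of vectors $v$ whose geodesic $\gamma_v$ is defined for all time. Write $(f_t)$ for the geodesic flow on $X$, write $\MM$ for the set of its invariant Borel probability measures, and write $h(\mu)$ for entropy.

Invariant measures over moduli space correspond to the members of $\MM$ that are invariant under the finite deck group, and the correspondence preserves entropy. All of our results therefore descend to moduli space.

For an essential simple closed curve $\alpha$ with length function $\ell_\alpha$, put
\[
s_\alpha=\sqrt{2\pi\ell_\alpha},\qquad e_\alpha=\grad s_\alpha .
\]
Fix a small $s_0>0$ and a smooth $\omega\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,s_0]$ and $0$ on $[2s_0,\infty)$. The function $\vr=\min(s_0,\min_\alpha s_\alpha)$ is comparable to the distance to the boundary. Define
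\[
\Theta=\sum_\alpha\Theta_\alpha,\qquad
\Theta_\alpha(v)=\frac{\omega(s_\alpha)}{s_\alpha}\sqrt{\langle v,e_\alpha\rangle^2+\langle v,Je_\alpha\rangle^2}.
\]
By McMullen's theorem \cite{McM}, $|v|+\Theta(v)$ is comparable to the Teichm\"uller norm of $v$.

Along a geodesic $\gamma$, let $\RR=R(\cdot,\gamma')\gamma'$ and consider the Riccati equation
\begin{equation}\label{eq:ric}
U'+U^2+\RR=0
\end{equation}
for symmetric operators on $(\gamma')^\perp$. For $v\in X$, the solutions along $\gamma_v$ that vanish at time $-T$ increase with $T$. We denote their limit at time $0$ by $U(v)\ge0$. The \emph{geometric potential} is $\ph^u=-\tr U$, and we put $\chi(\mu)=\int\tr U\,d\mu\in[0,\infty]$. This is the usual expression for the sum of the positive Lyapunov exponents.

A function $\psi$ on $T^1M$ is \emph{tame} if there are $C,a,b>0$ such that its lift to $T^1\TT$ satisfies
\[
|\psi(v)-\psi(w)|\le C\vr(v)^{-b}\dist(v,w)^a
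\quad\text{whenever }\dist(v,w)\le C^{-1}\vr(v)^b
\]
in the Sasaki metric. H\"older functions, powers of the systole and $\Theta$ are all tame.

\begin{condition}\label{cond:pot}
The potential has the form $\ph=q\ph^u-\lambda\Theta+\psi$, where $q,\lambda\ge0$ and $\psi$ is tame and bounded above.
\end{condition}

The \emph{pressure} of $\ph$ is
\[
P(\ph)=\sup\Big\{h(\mu)+\int\ph\,d\mu:\ \mu\in\MM,\ \int\ph\,d\mu>-\infty\Big\}.
\]
When it is finite, a measure attaining it is an \emph{equilibrium state}.

\begin{thma}[Finiteness of pressure]\label{thm:finite}
Let $\ph$ satisfy Condition \ref{cond:pot}. If $\frac52q+\lambda>1$, then $P(\ph)<\infty$. If $\frac52q+\lambda\le1$ and $\psi$ is bounded, then $P(\ph)=\infty$.
\end{thma}

\subsection{Equilibrium states}

\begin{thma}[Uniqueness]\label{thm:unique}
Let $\ph$ satisfy Condition \ref{cond:pot}, with $q+\lambda>0$ and $P(\ph)<\infty$. Then $\ph$ has at most one equilibrium state. If it exists, it is ergodic and fully supported.
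\end{thma}

For an orbit segment $(v,T)\in X\times[0,\infty)$, write $\Phi(v,T)=\int_0^T\ph(f_tv)\,dt$. Given compact sets $B\subset\TT$ and $K\subset M$, with $K$ possibly empty, put
\[
Z_B^K(\ph)=\sum_{g\in\Gamma}\ \sup e^{\Phi(v,T)}.
\]
The supremum is over orbit segments that avoid $K$ and have a lift running from $B$ to $gB$. The \emph{pressure at infinity} $P_\infty(\ph)$ is the infimum of those $p$ for which there are $\eps>0$ and a compact $K$ such that
\[
Z_B^K(\ph-p+\eps\Theta)<\infty\quad\text{for every compact }B\subset\TT .
\]
The term $\eps\Theta$ is needed because a deep excursion can take bounded time.

\begin{condition}[Strong positive recurrence]\label{cond:spr}
$P_\infty(\ph)<P(\ph)<\infty$.
\end{condition}

\begin{thma}[Existence]\label{thm:exist}
Every potential satisfying Conditions \ref{cond:pot} and \ref{cond:spr} has an equilibrium state. Moreover, if $\frac52q+\lambda>1$, then there is a constant $p_0$, independent of $\psi$, such that
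\begin{equation}\label{eq:Pinf}
P_\infty(\ph)\le p_0+\limsup_{\vr\to0}\psi,
\end{equation}
and $P_\infty(\ph)=-\infty$ when $d=1$.
\end{thma}

\begin{thma}[Ruelle's inequality]\label{thm:ruelle}
Every $\mu\in\MM$ satisfies $h(\mu)\le\chi(\mu)$. Normalized Liouville measure is the only $\mu\in\MM$ with $h(\mu)=\chi(\mu)<\infty$.
\end{thma}

\begin{cora}\label{cor:examples}
Each of the following potentials has exactly one equilibrium state. Here $q>2/5$, and $\psi$ is tame and bounded above.
\begin{enumerate}
\item $q\ph^u+\psi$, when $d=1$.
\item $q\ph^u+\psi$, for any $d$, when $\psi\to-\infty$ as $\vr\to0$.
\item $q\ph^u+\psi+N\zeta$, for any $d$, when $\psi$ is bounded, $\zeta\ge0$ is a nonzero compactly supported H\"older function, and $N$ is large.
\item $-\sys^{-a}$, for any $d$ and any $a>1/2$.
\end{enumerate}
\end{cora}

For $d\ge2$, we do not determine the values $q\ne1$ at which $q\ph^u$ itself has an equilibrium state.

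\subsection{Previous results in the literature}\label{sec:previous}

\subsubsection*{The Weil--Petersson flow}
Transitivity and density of closed orbits are proved in \cite{PWW,BMM1}. Hamenst\"adt showed that closed orbits approximate all ergodic measures, and related the invariant measures to those of the Teichm\"uller flow \cite{Ham1,Ham2}. The entropy of Liouville measure was computed in \cite{BMW}. We know of no earlier uniqueness theorem for equilibrium states of this flow.

Our estimates near the boundary rest on Wolpert's expansions \cite{W2,W3,W4}. They refine the use made of these expansions in \cite{BMW}, where the approximate Clairaut relation of \S\ref{sec:riccati} appears. For $d=1$, Gadre has studied the winding of cusp excursions \cite{Gad}.

\subsubsection*{Non-compact and singular systems}
Equilibrium states in pinched negative curvature are treated in \cite{OP,PPS}. Climenhaga, Thompson and Wang \cite{CTW} treat flows on locally compact spaces with specification, a Bowen property on compact reference sets, and finite entropy. This includes complete manifolds without pinching, but not the WP flow. For maps with singularities, Lima, Obata and Poletti prove uniqueness of measures of maximal entropy among adapted measures in a homoclinic class \cite{LOP}. Ruelle's inequality is known on non-compact spaces under bounds on the geometry or integrability hypotheses \cite{Riq,LQ}.

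\subsubsection*{Techniques}
Strong positive recurrence is due to Sarig \cite{Sar}. Our formulation by excursions follows \cite{GST,CTW}, and \S\ref{sec:exist} is in the spirit of the escape of mass inequalities of \cite{ITV}. Coding returns to a compact set by group elements is also used in \cite{LL}. Good orbit segments and Riccati estimates for the geometric potential are used in \cite{BCFT}. Lemma \ref{lem:katok} is a variant of the uniform Katok estimates of \cite{Bow,CT}, and as in \cite{CTW} we prove it through an induced map. The idea of gaining pressure by alternating between two phases is the Landau--Peierls argument from one-dimensional statistical mechanics.

\subsection{Organization}
In \S\ref{sec:basic} we collect the geometric background, and in \S\ref{sec:riccati} we estimate the unstable Jacobian. In \S\ref{sec:counting} we prove the first half of Theorem \ref{thm:finite}. In \S\ref{sec:spec} we develop shadowing and distortion estimates. These give the second half of Theorem \ref{thm:finite} and Ruelle's inequality in \S\ref{sec:sharp}, and Theorem \ref{thm:unique} in \S\ref{sec:unique}. We prove Theorem \ref{thm:exist} and Corollary \ref{cor:examples} in \S\ref{sec:exist}.

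\section{Definitions and basic properties}\label{sec:basic}

The letter $C$ denotes constants that may change from line to line. A point or vector lies \emph{over} $K\subset M$ if it projects into $K$.

\subsection{Weil--Petersson geometry}
We use the following results.

\smallskip\noindent(W1) \cite{DW,W1}
The metric is K\"ahler with negative sectional curvature. Any two points of $\TT$ are joined by a unique geodesic, which lies in $\TT$. The completion is the $\mathrm{CAT}(0)$ space obtained by adjoining nodal surfaces. Each $\ell_\alpha$ is convex. In particular, geodesic segments with endpoints in a compact subset of $\TT$ stay in a compact subset.

\smallskip\noindent(W2) \cite{W2,W3}
For equal or disjoint curves of bounded length,
\begin{gather*}
\langle e_\alpha,e_\beta\rangle=\delta_{\alpha\beta}+O(s_\alpha^3s_\beta^3),\qquad \langle e_\alpha,Je_\beta\rangle=0,\\
\nabla_ve_\alpha=\frac3{s_\alpha}\langle v,Je_\alpha\rangle Je_\alpha+O(s_\alpha^3|v|).
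\end{gather*}

\smallskip\noindent(W3) \cite{W4}, \cite[\S4]{BMW}
The complex line through $e_\alpha$ has curvature $-6s_\alpha^{-2}+O(1)$. In the frame given by a pants decomposition of bounded length, all other components of the curvature tensor are bounded. With (W2), this gives, for unit vectors $v$ and $w$,
\[
\langle R(w,v)v,w\rangle=-\sum_{s_\alpha\le2s_0}\frac6{s_\alpha^2}\big(\langle v,e_\alpha\rangle\langle w,Je_\alpha\rangle-\langle v,Je_\alpha\rangle\langle w,e_\alpha\rangle\big)^2+O(1).
\]
So $\|R\|\le C\vr^{-2}$. Also $\|\nabla R\|\le C\vr^{-b}$ for some $b$ \cite[\S5]{BMW}.

\smallskip\noindent(W4) \cite{W1,W3}
The distance from $x$ to the closed convex set $\{\ell_\alpha=0\}$ is at most $s_\alpha(x)$. The Fenchel--Nielsen twist field is $\frac12J\grad\ell_\alpha$. Hence the Dehn twist about $\alpha$ moves $x$ by at most $Cs_\alpha(x)^3$ when $s_\alpha(x)\le2s_0$.

\smallskip\noindent(W5) \cite{BMW}
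Liouville measure on $T^1M$ is finite, is carried by $X$, and is ergodic. After normalization, its entropy is finite and equals the sum $\chi$ of its positive Lyapunov exponents.

\smallskip
We take $s_0$ so small that curves with $s_\alpha\le2s_0$ are disjoint and satisfy $|e_\alpha|\le2$. Then $\vr$ is $2$-Lipschitz, and $|(\log\vr)'|\le\Theta$ almost everywhere along a geodesic. The sets $\{\vr\ge\eps\}\subset M$ are compact by Mumford's criterion.

\subsection{The Riccati equation}
Comparison with constant curvature gives two bounds on a nonnegative solution of \eqref{eq:ric}. First, if it is defined on $(0,t]$, then
\begin{equation}\label{eq:apriori}
\|U(t)\|\le C/\min\big(t,\vr(\gamma(t))\big).
\end{equation}
Second, if the curvature is at most $-\kappa^2$ on $[t-r,t]$, then $U(t)\ge\kappa\tanh(\kappa r)$.

It follows that $\ph^u$ is bounded over compact sets. It is upper semicontinuous on $X$, being a decreasing limit of continuous functions.

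\begin{lemma}\label{lem:compare}
Let $U_1,U_2$ be fields of symmetric operators along a geodesic, with $U_1+U_2\ge2m(t)\ge0$. Put $D=U_1-U_2$ and $E=(U_1'+U_1^2)-(U_2'+U_2^2)$. Then
\[
D(t)=Z_{0,t}^*D(0)Z_{0,t}+\int_0^tZ_{u,t}^*E(u)Z_{u,t}\,du,
\qquad\|Z_{u,t}\|\le e^{-\int_u^tm}.
\]
\end{lemma}

\begin{proof}
With $H=\frac12(U_1+U_2)$ we have $D'+HD+DH=E$. Let $Z'=HZ$ and $Z(0)=I$. Then $(Z^*DZ)'=Z^*EZ$, and we take $Z_{u,t}=Z(u)Z(t)^{-1}$.
\end{proof}

In particular, the limit defining $U$ is uniform on any compact invariant set, so $\ph^u$ is continuous there.

\subsection{Strict convexity}

\begin{lemma}\label{lem:convex}
Let $K\subset M$ be compact. For every small $r>0$ there is $\kappa>0$ with the following property. Let $\sigma$ be a geodesic segment or line in $\TT$, let $\gamma\colon[-r,r]\to\TT$ be a unit speed geodesic with $\gamma(0)$ over $K$, and put $\rho(t)=\dist(\gamma(t),\sigma)$. Then
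\[
\max\big(\rho(-r),\rho(r)\big)\ge\rho(0)+\kappa\min(\rho(0),r).
\]
\end{lemma}

\begin{proof}
We prove this for any closed convex set $\sigma$. If $\rho(0)>r$, replace $\sigma$ by its closed $(\rho(0)-r)$-neighborhood. Thus we may assume $\rho(0)\le r$.

The ball of radius $3r$ about $\gamma(0)$ is convex and has curvature at most $-a^2$, for some $a>0$ depending only on $K$. It contains all the relevant nearest points. By Hessian comparison, $y=\sinh(a\rho)$ satisfies $y''\ge a^2y$ in the sense of distributions. So $y(r)+y(-r)\ge2\cosh(ar)\,y(0)$, which gives the claim.
\end{proof}

A bounded convex function on the line is constant. The lemma therefore shows that two complete geodesics of $\TT$ at bounded distance have the same image.

\section{Expansion near the boundary}\label{sec:riccati}

\begin{proposition}\label{prop:riccati}
For each $A<5/2$ there is $C_A$ with the following property. For each compact $K\subset M$ there is $C_K$ such that every orbit segment $(v,T)$ with both endpoints over $K$ satisfies
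\begin{gather}
A\int_0^T\Theta-C_AT-C_K\ \le\ \int_0^T\tr U\ \le\ \frac52\int_0^T\Theta+C_AT+C_K,\label{eq:jac}\\
\int_0^T\Theta\ \le\ \sum_\alpha\int_0^T\omega(s_\alpha)\frac{|s_\alpha'|}{s_\alpha}+C_AT+C_K.\label{eq:tv}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: one short curve.}
Fix $\alpha$ with $s_\alpha\le2s_0$, and drop the subscript. Put
\[
a=\langle\gamma',e\rangle=s',\qquad b=\langle\gamma',Je\rangle,\qquad N=aJe-be .
\]
Then $N\perp\gamma'$. Since $J$ is parallel, (W2) gives
\[
a'=\frac{3b^2}s+O(s^3),\qquad b'=-\frac{3ab}s+O(s^3),\qquad N'=O(s^3).
\]
Now put
\[
y=\sqrt{a^2+b^2+s^2},\qquad k=y/s,\qquad c=a/y,\qquad n=N/y .
\]
We have $1\le k\le C/s$, $\ ck=(\log s)'$, and $\Theta_\alpha\le\omega(s)k\le\Theta_\alpha+1$.

The leading terms cancel in $aa'+bb'$, so $y'=O(s)$, that is, $y'/y=O(1/k)$. Using $b^2=y^2-a^2-s^2$, we obtain
\begin{equation}\label{eq:ode}
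k'=-ck^2+O(1),\qquad c'=3(1-c^2)k+O(1/k),\qquad n'=O(1/k).
\end{equation}
Also $k^2|n|^2=k^2+O(1)$, and $k_\alpha k_\beta\langle n_\alpha,n_\beta\rangle=O(1)$ for $\alpha\ne\beta$. In this notation (W3) reads
\[
\RR=-\sum_\alpha6k_\alpha^2\,n_\alpha\otimes n_\alpha+O(1).
\]

\emph{Step 2: approximate solutions.}
For a smooth $G\colon[-1,1]\to[0,\infty)$, define
\[
V=\sum_\alpha\omega(s_\alpha)\,k_\alpha G(c_\alpha)\,n_\alpha\otimes n_\alpha .
\]
At most $d$ terms are nonzero, and $k_\alpha$ is bounded where $0<\omega(s_\alpha)<1$. So Step 1 gives
\begin{gather}
V'+V^2+\RR=\sum_\alpha\omega(s_\alpha)\big(F_G(c_\alpha)-6\big)k_\alpha^2\,n_\alpha\otimes n_\alpha+O(1),\label{eq:V}\\
\text{where}\quad F_G=3(1-c^2)G'-cG+G^2.\notag
\end{gather}
Moreover $\tr V=\sum_\alpha\omega(s_\alpha)k_\alpha G(c_\alpha)+O(1)$.

The function $\omega(s)ck$ is the derivative of a function of $s$. By \eqref{eq:ode},
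\[
3\omega(s)(1-c^2)k=(\omega(s)c)'+O(1).
\]
Summing over $\alpha$ and integrating, we find
\begin{equation}\label{eq:cob}
\Big|\int_0^T\sum_\alpha\omega(s_\alpha)c_\alpha k_\alpha\Big|\le C_K,\qquad
\int_0^T\sum_\alpha\omega(s_\alpha)(1-c_\alpha^2)k_\alpha\le C(1+T).
\end{equation}
Since $1\le|c|+(1-c^2)$, the second bound proves \eqref{eq:tv}.

\emph{Step 3: the upper bound.}
Take $G=(5+c)/2$, for which $F_G=6+\frac74(1-c^2)\ge6$. By \eqref{eq:V}, for a large constant $m$ the operator $U_1=V+m$ satisfies $U_1'+U_1^2+\RR\ge0$. Lemma \ref{lem:compare} with $U_2=U$ gives
\[
U(t)\le V(t)+m+e^{-mt}\|U(0)\| .
\]
Take traces and integrate. The upper bound in \eqref{eq:jac} follows from \eqref{eq:apriori} and \eqref{eq:cob}.

\emph{Step 4: the lower bound.}
Choose $\eps\in(0,1)$ with $A<\frac52-\eps$, and put $c_0=1-\eps/3$. Because $\int_{c_0}^1(1-c^2)^{-1}dc=\infty$, there is a smooth nondecreasing $G$ with
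\[
G=2-\eps\ \text{ on }[-1,c_0],\qquad G(1)=3-\eps,\qquad 3(1-c^2)G'\le\eps .
\]
On $[-1,c_0]$ we have $F_G\le G+G^2\le6$. On $[c_0,1]$ we have
\[
6+cG-G^2\ge(3-G)(2+G)-3(1-c)\ge\eps,
\]
so $F_G\le6$ there as well. By \eqref{eq:V}, $V'+V^2+\RR\le m^2$ for a large constant $m$.

The operator $U_1=U+m$ satisfies $U_1'+U_1^2+\RR\ge m^2$. Lemma \ref{lem:compare} with $U_2=V$ gives
\[
U(t)\ge V(t)-m-e^{-mt}\|V(0)\| .
\]
Finally, $G(c)>A+c/2$ at $c=\pm1$. Hence $G(c)\ge A+c/2-C(1-c^2)$ on $[-1,1]$ for a large $C$. Taking traces and using \eqref{eq:cob} completes the proof.
\end{proof}

\begin{corollary}\label{cor:tempered}
Let $\mu\in\MM$ be ergodic. If $\chi(\mu)<\infty$, then $\int\Theta\,d\mu<\infty$. If $\int\Theta\,d\mu<\infty$, then $\log\vr(f_tv)=o(|t|)$ as $t\to\pm\infty$ for $\mu$-a.e.\ $v$.
\end{corollary}

\begin{proof}
For the first claim, apply \eqref{eq:jac} along the returns of a typical orbit to a compact set, and use the ergodic theorem. For the second, $(\log\vr)'$ is integrable, so $t^{-1}\log\vr(f_tv)$ converges almost everywhere. The limit is $0$ by recurrence.
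\end{proof}

\section{Counting bounds and finiteness of pressure}\label{sec:counting}

\subsection{A Poincar\'e series}

\begin{proposition}\label{prop:count}
For every $\theta>1$ there is $p$ such that, for every compact $B\subset\TT$,
\[
\sum_{g\in\Gamma}\ \sup_c\ \exp\Big(-\int\big(\theta\,\Theta(c')+p\,|c'|\big)\Big)<\infty .
\]
The supremum is over piecewise smooth paths $c$ in $\TT$ from $B$ to $gB$.
\end{proposition}

For a curve $\beta$ crossing $\alpha$, let $\tw_\alpha(\beta,x)$ be Minsky's twisting number. It is the signed length of the orthogonal projection of a lift of $\beta$ to a lift of $\alpha$ that it crosses, divided by $\ell_\alpha(x)$. Let $L$ be twice a Bers constant. We use three facts; see \cite{Min} and \cite[\S\S3--4]{CRS}.

\smallskip\noindent(T1)
Let $t_\alpha$ be the Fenchel--Nielsen twist coordinate for any pants decomposition containing $\alpha$, normalized so that a Dehn twist changes it by $1$. Then $t_\alpha-\tw_\alpha(\beta,\cdot)$ varies by at most $4$ over $\TT$ \cite[Lemma 3.5]{Min}.

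\smallskip\noindent(T2)
If $\ell_\alpha\le L$, then $\ell_\alpha|\tw_\alpha(\beta,\cdot)|\le\ell_\beta+C$. Indeed, the projection is $1$-Lipschitz, and the parts of the lift outside the collar of $\alpha$ have bounded projection.

\smallskip\noindent(T3)
If $\alpha$ belongs to a pants decomposition with lengths at most $L$, then some curve crossing $\alpha$ has length at most $C(1+|\log\ell_\alpha|)$.

\begin{proof}[Proof of Proposition \ref{prop:count}]
After adding paths of bounded cost at the two ends, we may take $B=\{o\}$. By (W2), there is $\delta_0>0$ such that a curve of length at most $L/2$ keeps length at most $L$ along any path of length $\delta_0$.

Cut a path $c$ from $o$ to $go$ into $k\le1+\delta_0^{-1}\int|c'|$ arcs of length at most $\delta_0$, with endpoints $x_0,\dots,x_k$. Choose a pants decomposition $\mathcal P_i$ whose lengths are at most $L$ on the $i$th arc. Let $\mathcal P_0$ be a fixed finite filling set of curves.

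A \emph{run} is a pair $(\alpha,I)$, where $I\subset\{1,\dots,k\}$ is a maximal interval such that $\alpha\in\mathcal P_i$ for all $i\in I$. Let $c_I$ be the corresponding part of $c$. Each end of $c_I$ is either $o$, or $go$, or a point where $\alpha$ crosses a curve of length at most $L$. So $\ell_\alpha$ is bounded below at both ends.

Let $\beta$ be the first curve of $\mathcal P_{\min I-1}$, in a fixed enumeration of all curves, that crosses $\alpha$. Put
\[
n(\alpha,I)=\lfloor\tw_\alpha(\beta,x_{\max I})\rfloor .
\]

\emph{Step 1: the integers $n(\alpha,I)$ nearly determine $g$.}
Suppose we are given $k$. Suppose also that for each $i$ we are told which of the $d$ curves of $\mathcal P_i$ end their run at $x_i$, and the integers attached to those runs. We claim that at most $C^k$ elements $g$ are compatible with these data.

There are boundedly many choices for $\mathcal P_1$. Suppose $\mathcal P_1,\dots,\mathcal P_i$ are known, and use Fenchel--Nielsen coordinates for $\mathcal P_i$. By (T1), we know up to a bounded error the twist coordinates of $x_i$ about the curves whose runs end there. The lengths of these curves are bounded above and below.

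The curves of $\mathcal P_{i+1}\setminus\mathcal P_i$ are disjoint from $\mathcal P_i\cap\mathcal P_{i+1}$, so their lengths do not depend on the remaining twists. After applying a known multitwist, the coordinates on which they do depend lie in a fixed compact set, provided we allow the lengths of $\mathcal P_i\cap\mathcal P_{i+1}$ to vanish. Only finitely many curves have length at most $L$ somewhere in this compact family. There are also only finitely many topological types of $\mathcal P_i$. Thus $\mathcal P_{i+1}$ has boundedly many choices.

At $x_k$ every run ends. All coordinates of $go$ are then known up to a bounded error, which leaves boundedly many choices for $g$.

\emph{Step 2: the size of $n(\alpha,I)$.}
Let $\ell_*$ be the minimum of $\ell_\alpha$ on $c_I$. By McMullen's comparison, we can cut $c_I$ into at most $C(\#I+\int_{c_I}\Theta)$ pieces, each contained in one arc and of Teichm\"uller length at most $1$.

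At the start of a piece, choose a curve $\beta'$ as in (T3). By Wolpert's inequality its length changes by a factor of at most $e^2$ along the piece. By (T2), $|\tw_\alpha(\beta',\cdot)|\le C(1+|\log\ell_*|)/\ell_*$ at both ends of the piece. By (T1), applied to both $\beta$ and $\beta'$, the change in $\tw_\alpha(\beta,\cdot)$ across the piece obeys a bound of the same form. At the start of $c_I$, (T2) shows that $\tw_\alpha(\beta,\cdot)$ is bounded. So for every $\eta>0$,
\[
|n(\alpha,I)|\le C_\eta\Big(\#I+\int_{c_I}\Theta\Big)\ell_*^{-1-\eta}.
\]
Along $c_I$ the function $s_\alpha$ descends to $\sqrt{2\pi\ell_*}$ and comes back. This gives $\log(1/\ell_*)\le\int_{c_I}\Theta_\alpha+C$. Hence
\[
\log(2+|n(\alpha,I)|)\le(1+\eta)\int_{c_I}\Theta_\alpha+\eta\int_{c_I}\Theta+C_\eta\#I .
\]
Each arc belongs to exactly $d$ runs. Summing over runs gives
\[
\sum\log(2+|n(\alpha,I)|)\le\big(1+(d+1)\eta\big)\int_c\Theta+C_\eta k .
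\]

\emph{Step 3: summation.}
Choose $\eta>0$ and $\theta'>1$ with $\theta'(1+(d+1)\eta)\le\theta$. Then
\[
e^{-\theta\int_c\Theta}\le C^k\prod(2+|n(\alpha,I)|)^{-\theta'} .
\]
There are at most $dk$ runs, and $\sum_n(2+|n|)^{-\theta'}<\infty$. By Step 1, the series is bounded by $\sum_kC^ke^{-p\delta_0(k-1)}$, with $C$ independent of $p$. This converges for large $p$.
\end{proof}

\subsection{Entropy of induced maps}\label{sec:induced}

Let $\mu\in\MM$ and $F=f_\tau$, where $\tau>0$. Let $Y\subset X$ be a Borel set of positive measure. Choose a Borel lift $v\mapsto\hat v$ of $Y$ to a set $\hat Y\subset T^1\TT$ whose footpoints lie in a compact set $B$.

Let $F_Y$ be the first return map of $F$ to $Y$, and let $m$ be the normalized restriction of $\mu$. Let $T_N(v)\in\tau\mathbb N$ be the flow time of the $N$th return. Define the \emph{label} $g_N(v)\in\Gamma$ by $f_{T_N(v)}\hat v\in g_N(v)\hat Y$, and let $\xi_N$ be the partition of $Y$ by the values of $(g_N,T_N)$. Each label occurs with boundedly many values of $T_N$, since geodesics minimize distance.

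If almost every $F$-orbit meets $Y$, the formulas of Kac and Abramov give
\begin{equation}\label{eq:abramov}
\begin{gathered}
\bar T:=\int T_1\,dm=\frac\tau{\mu(Y)},\qquad h_m(F_Y)=\bar Th(\mu),\\
\int\Phi(v,T_N)\,dm=N\bar T\int\ph\,d\mu .
\end{gathered}
\end{equation}
For ergodic $\mu$, the map $f_\tau$ is ergodic for all but countably many $\tau$. For such $\tau$ the hypothesis on $Y$ is automatic.

\begin{lemma}\label{lem:entropy}
We have $Nh_m(F_Y)\le H_m(\xi_N)$. If $G$ is a Borel function on $Y$ with integrable negative part, then
\begin{equation}\label{eq:gibbs}
Nh_m(F_Y)+\int G\,dm\le H_m(\xi_N)+\int G\,dm\le\log\sum_{w\in\xi_N}\sup_we^G .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $v$ and $v'$ have the same two-sided $\xi_N$-name under $F_Y^N$. The geodesics through $\hat v$ and $\hat v'$ are then boundedly close at a sequence of times unbounded in both directions. By convexity they are boundedly close at all times, so they coincide up to a time shift. Thus the name determines the oriented geodesic through $\hat v$.

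Fix $o\in B$. Let $x(v)$ be the signed position of $\hat v$ on its geodesic, measured from the point nearest to $o$. The function $x$ is bounded, and $v$ is determined by its name together with $x(v)$. The difference $x(F_Y^Nv)-x(v)$ depends only on the name.

Reducing $x$ modulo a large number presents $F_Y^N$ as an extension of the name process by circle rotations. Such an extension adds no entropy, so $Nh_m(F_Y)\le H_m(\xi_N)$. The last inequality in \eqref{eq:gibbs} is Jensen's inequality.
\end{proof}

\begin{corollary}\label{cor:upper}
Let $\mu$ be ergodic with $\int\ph\,d\mu>-\infty$, and suppose that almost every orbit avoids $K$. If $Z_B^K(\ph-p)<\infty$ for every compact $B$, then $h(\mu)+\int\ph\,d\mu\le p$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:gibbs} with $G=\Phi(v,T_N)-pT_N$. By \eqref{eq:abramov}, the quantity $N\bar T(h(\mu)+\int\ph\,d\mu-p)$ is bounded above independently of $N$.
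\end{proof}

\subsection{Upper bounds for the pressure}\label{sec:upper}

Suppose $\frac52q+\lambda>1$. Choose $A<5/2$ and $\eps>0$ with $qA+\lambda\ge1+2\eps$. By \eqref{eq:jac}, an orbit segment from $B$ to $gB$ that avoids $K$ satisfies
\[
\Phi(v,T)+\eps\int_0^T\Theta\le-(1+\eps)\int_0^T\Theta+\Big(qC_A+\sup_{T^1(M\setminus K)}\psi\Big)T+C_B .
\]
Proposition \ref{prop:count} with $\theta=1+\eps$ now gives $p_0$, independent of $\psi$, $B$ and $K$, such that
\begin{equation}\label{eq:Zfinite}
Z_B^K(\ph-p+\eps\Theta)<\infty\qquad\text{for }p\ge p_0+\sup_{T^1(M\setminus K)}\psi .
\end{equation}
Taking $K=\emptyset$ in Corollary \ref{cor:upper} and using the ergodic decomposition proves the first half of Theorem \ref{thm:finite}. Taking $K$ large proves \eqref{eq:Pinf}.

Now let $d=1$ and $K=\{\vr\ge s_0/2\}$. A lifted segment avoiding $K$ stays in a single set $\{s_\alpha<s_0/2\}$. The stratum $\{\ell_\alpha=0\}$ is one point, so by (W4) the segment has length at most $s_0$. Hence \eqref{eq:Zfinite} holds for every real $p$, and $P_\infty(\ph)=-\infty$.

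\section{Specification and the Bowen property}\label{sec:spec}

\subsection{Shadowing}

A \emph{$\delta'$-chain} is a sequence of geodesic segments in $\TT$ in which the final tangent vector of each is within $\delta'$ of the initial tangent vector of the next.

\begin{lemma}\label{lem:shadow}
Given a compact $K\subset M$, a number $T_0>0$ and a small $\delta>0$, there is $\delta'>0$ with the following property. Consider a $\delta'$-chain whose segments have length at least $T_0$ and endpoints over $K$. If the chain is finite, the geodesic joining its first and last points passes within $\delta$ of all the endpoints, in order. If it is bi-infinite, some complete geodesic does so.
\end{lemma}

\begin{proof}
Take $r\le T_0$ and $\kappa$ from Lemma \ref{lem:convex}. For a finite chain, let $\sigma$ be the joining geodesic. The distance to $\sigma$ is convex on each segment. Its maximum $D$ over the chain, if positive, is therefore attained at an endpoint $x$ where two segments meet.

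Prolong the segment containing $x$ for time $r$ beyond $x$. The prolongation stays within $C\delta'$ of the neighboring segment. Lemma \ref{lem:convex} gives $D+C\delta'\ge D+\kappa\min(D,r)$, so $D\le\delta$ when $\delta'$ is small.

Nearest point projection to $\sigma$ now preserves distances up to $O(\delta)$ along each segment and each prolongation. Since $\delta$ is much smaller than $r$, the projected endpoints occur in order.

For a bi-infinite chain, take a limit over finite subchains. The closed $\delta$-balls about the endpoints are compact subsets of $\TT$. By (W1), the limit is a complete geodesic in $\TT$.
\end{proof}

\subsection{Good orbit segments}

For $t\in[0,T]$, write $\underline t=\min(t,T-t)$.

\begin{definition}
An orbit segment $(v,T)$ is \emph{$(K,\eta,L)$-good} if the following hold for every $t\in[0,T]$. During each of $[0,t]$ and $[T-t,T]$, it spends time at least $t/2-L$ over $K$. In addition, $\vr(f_tv)\ge e^{-L-\eta\underline t}$.
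\end{definition}

For a geodesic segment $c$, let $\Phi_*(c)$ be the infimum of $\Phi$ over the orbit segments that have a lift with endpoints within $\delta$ of those of a lift of $c$. The scale $\delta$ will be clear from the context.

\begin{lemma}\label{lem:bowen}
Fix a compact $K\subset M$ and finitely many tame functions $\psi_j$. There is $\eta>0$ such that for every $L$ there are $\delta_0,Q>0$ with the following property.

Let $\gamma\colon[0,T]\to\TT$ be a lift of a $(K,\eta,L)$-good segment with $T\ge1$. Let $\sigma$ be a geodesic passing within $\delta\le\delta_0$ of $\gamma(0)$ and $\gamma(T)$. Then $\sigma$, prolonged slightly if necessary, has a unit speed parametrization for which $\dist(\gamma(t),\sigma(t))\le Q\delta$ on $[0,T]$ and
\[
\int_0^T|\psi_j(\gamma')-\psi_j(\sigma')|\le Q,\qquad
\int_{1/2}^T|\tr U(\gamma')-\tr\tilde U|\le Q .
\]
Here $\tilde U$ is any nonnegative solution of \eqref{eq:ric} along $\sigma$ on $(1/4,T]$.
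\end{lemma}

Near its endpoints a good segment lies over a compact set depending only on $L$. So if $\psi-\lambda\Theta$ is one of the $\psi_j$, we may enlarge $Q$ to obtain
\begin{equation}\label{eq:Phistar}
\Phi_*(\gamma)\ge\Phi(\gamma'(0),T)-Q .
\end{equation}

\begin{proof}
In this proof, constants $C$ may depend on $L$.

\emph{Step 1: exponential closeness.}
The function $\rho(t)=\dist(\gamma(t),\sigma)$ is convex and at most $\delta$. Take $r,\kappa$ from Lemma \ref{lem:convex}, and assume $\delta_0\le r$.

Suppose $\gamma(t)$ lies over $K$ and $\rho$ is nonincreasing on $[t-r,t+r]$. Then $\rho(t)\le\rho(t-r)/(1+\kappa)$. The symmetric statement holds where $\rho$ is nondecreasing. A set of times of measure $u$ contains at least $u/r$ points that are $r$-separated. Goodness therefore gives $\rho(t)\le C\delta e^{-2\beta\underline t}$, where $\beta>0$ depends only on $K$.

Orient $\sigma$ in the direction of $\gamma$, and let $\pi(t)$ be the parameter of its point nearest to $\gamma(t)$. If $|t-t'|\ge1/4$, the triangle inequality shows that $\pi(t)-t$ and $\pi(t')-t'$ differ by at most $\rho(t)+\rho(t')$. Normalizing by $\pi(T/2)=T/2$, we obtain
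\[
\dist(\gamma(t),\sigma(t))\le\eps(t):=C\delta e^{-2\beta\underline t}.
\]
For any prescribed exponent $b$, the choice $\eta\le\beta/b$ ensures that
\begin{equation}\label{eq:absorb}
\vr(\gamma(t))^{-b}\eps(t)\le C\delta e^{-\beta\underline t}.
\end{equation}
We take $b$ large in terms of (W3) and the exponents of the $\psi_j$, and then take $\delta_0$ small.

On the ball of radius $\vr/4$ about $\gamma(t)$ we have $\|R\|\le C\vr^{-2}$. The Jacobi field estimate on a time interval of length comparable to $\vr$ shows that $\gamma'(t)$ and the parallel transport of $\sigma'(t)$ differ by at most $C\eps(t)/\vr$. Tameness and \eqref{eq:absorb} now bound $|\psi_j(\gamma')-\psi_j(\sigma')|$ by a function that decays exponentially in $\underline t$. This proves the first integral estimate.

\emph{Step 2: the Riccati solutions.}
Extend $U$ and $\tilde U$ by the identity on the velocity directions, and extend the curvature operators there by minus the identity. Equation \eqref{eq:ric} still holds.

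Transport $\tilde U$ from $\sigma(t)$ to $\gamma(t)$ along the connecting geodesic, and call the result $\hat U$. The covariant derivative in $t$ of this transport has norm at most $C\|R\|\eps(t)$. By (W3), \eqref{eq:apriori} and Step 1, for $t\ge1/2$ we have
\[
\|\hat U'+\hat U^2+\RR\|\le C\vr^{-b}\eps(t)\le Ce^{-\beta\underline t}.
\]
Apply Lemma \ref{lem:compare} to $U$ and $\hat U$, starting at time $1/2$. Both operators are bounded at that time. Since $U$ is uniformly positive over $K$, we can take $m(t)=m_0\mathbf 1_K(\gamma(t))$ with $m_0>0$.

Goodness gives $\int_u^tm\ge m_0(t/2-L-u)$. Hence
\[
\int_u^Te^{-2\int_u^tm}\,dt\le\min\big(T-u,\,C(1+u)\big)\le C(1+\underline u).
\]
It follows that
\[
\int_{1/2}^T\|U-\hat U\|\le C+C\int_0^Te^{-\beta\underline u}(1+\underline u)\,du,
\]
which is bounded independently of $T$.
\end{proof}

\begin{lemma}\label{lem:pesin}
Let $\mu$ be ergodic with $\int\Theta\,d\mu<\infty$, and let $K\subset M$ be compact with $\mu(T^1K)>1/2$. Let $\eta>0$, and let $\zeta$ be a bounded Borel function. For all large $L$ there is a set $Y\subset\supp\mu$ of positive measure with the following property. Every orbit segment $(v,T)$ with both endpoints in $Y$ is $(K,\eta,L)$-good and satisfies
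\begin{equation}\label{eq:typical}
\Big|\int_I\zeta(f_uv)\,du-|I|\int\zeta\,d\mu\Big|\le\frac{|I|}4+L
\end{equation}
for all intervals $I$ of the form $[0,t]$ or $[T-t,T]$.
\end{lemma}

\begin{proof}
By the ergodic theorem and Corollary \ref{cor:tempered}, almost every point satisfies the corresponding one-sided bounds, in both time directions, for some $L$. Let $Y$ be the set of points of $\supp\mu$ for which a given large $L$ works.
\end{proof}

\subsection{Gluing}

\begin{lemma}\label{lem:compact}
Let $\Omega\subset X$ be compact and invariant, let $B\subset\TT$ be compact, and let $p>P(\ph)$. Then $Z_B^\emptyset(\ph-p)$ is finite when its suprema are restricted to orbit segments in $\Omega$.
\end{lemma}

\begin{proof}
Divide $B$ into finitely many small pieces. Consider two segments in $\Omega$, of lengths in $[n,n+1)$, whose lifts start in the same piece. If they stay sufficiently close in $T^1M$ during $[0,n]$, then their lifts stay close too. Their group elements then differ by a member of a fixed finite set.

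So the part of the series coming from lengths in $[n,n+1)$ is at most $Ce^{-pn}$ times a partition sum over an $(n,\eps)$-separated subset of $\Omega$, for a fixed $\eps$. The potential is continuous on $\Omega$. By the classical variational principle, these partition sums grow at exponential rate at most $P(\ph)$.
\end{proof}

We now fix \emph{gluing data}. Choose a compact $K\subset M$, a number $T_0>0$, and a scale $\delta>0$ that is small compared with $T_0$ and the injectivity radius on $K$. Let $\delta'\le\delta/10$ be given by Lemma \ref{lem:shadow} at scale $\delta/2$ for a compact neighborhood of $K$. We say that two vectors are \emph{near} each other if their distance is less than $\delta'/2$.

Choose vectors $u_1,w_1,u_2,w_2$ over $K$, together with lifts $\hat u_i,\hat w_i$. By (W5), there are two orbit segments of length at least $T_0$, one from near $w_1$ to near $u_2$ and one from near $w_2$ to near $u_1$. We call them \emph{connectors}.

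For $i=1,2$, let $W_i$ be a finite set of geodesic segments in $M$ of length at least $T_0$, each running from near $u_i$ to near $w_i$. The lift of such a segment that starts near $\hat u_i$ ends near $g\hat w_i$ for a unique $g$, its \emph{label}. We require the members of $W_i$ to have distinct labels.

A \emph{word} of length $k$ is an element of $(W_1\times W_2)^k$. With the connectors inserted, it lifts to a $\delta'$-chain from near $\hat u_1$ to near $g\hat u_1$. We call $g$ the \emph{product} of the word. Let $\sigma_g$ be the geodesic from the footpoint of $\hat u_1$ to its image under $g$. By Lemma \ref{lem:shadow} and convexity, $\sigma_g$ passes within $\delta$ of all the endpoints of the chain, in order.

\begin{definition}
The pair $(W_1,W_2)$ is \emph{$C_0$-decodable} if the following holds. Whenever two words have the same length and product and agree before some position, their segments in that position have lengths differing by at most $C_0$.
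\end{definition}

\begin{proposition}\label{prop:glue}
Suppose $P=P(\ph)<\infty$. Write $|c|$ for the length of $c$, and put $S(W)=\sum_{c\in W}e^{\Phi_*(c)-P|c|}$. If $(W_1,W_2)$ is $C_0$-decodable, then
\[
S(W_1)S(W_2)\le C_1,
\]
where $C_1$ depends only on $\ph$, the gluing data and $C_0$.
\end{proposition}

\begin{proof}
Fix the length and the product $g$ of a word, together with an initial part of it. Up to an error $\delta'$, the possible endpoints of the next segment are distinct $\Gamma$-translates of one point. They all lie within $\delta$ of a piece of $\sigma_g$ of length $C_0+O(\delta)$. Since the translates are more than $10\delta$ apart, their number is at most some $D=D(C_0,\delta)$. So at most $D^{2k}$ words of length $k$ have product $g$.

By Lemma \ref{lem:shadow}, each bi-infinite word is shadowed by a complete geodesic. As the $W_i$ are finite, (W1) shows that all these geodesics project into one compact invariant set $\Omega$. The parts that follow a connector lie in a compact set independent of the $W_i$, and $\ph$ is bounded there.

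Let $P<p\le P+1$, and define $S_p$ like $S$ with $p$ in place of $P$. Extend each word of length $k$ to a bi-infinite word. This shows that the finite series of Lemma \ref{lem:compact} is at least
\[
D^{-2k}\big(C^{-1}S_p(W_1)S_p(W_2)\big)^k
\]
for every $k$, with $C$ independent of the $W_i$ and $p$. Therefore $S_p(W_1)S_p(W_2)\le CD^2$. Let $p\downarrow P$.
\end{proof}

\section{Sharpness of the threshold and Ruelle's inequality}\label{sec:sharp}

\subsection{Infinite pressure}

Fix a curve $\alpha$, and let $D\in\Gamma$ be a nontrivial power of the Dehn twist about it. Let $z_0$ be a point of the completion whose only node is $\alpha$. Choose $R>0$ so small that, on the closed ball of radius $R$ about $z_0$, we have $s_\alpha\le s_0$ and all other lengths are bounded below. This ball is convex and $D$-invariant.

Fix $x_0\in\TT$ within $R/2$ of $z_0$. Let $\Delta>0$ be its distance to $\{\ell_\alpha=0\}$, and let $\delta\le\Delta/4$.

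\begin{lemma}\label{lem:depth}
There is $c>0$ with the following property. If $x,y$ are within $\delta$ of $x_0$ and $n\ge1$, then $s_\alpha\ge cn^{-1/2}$ along the geodesic $\sigma$ from $x$ to $D^ny$.
\end{lemma}

\begin{proof}
Let $w\in\sigma$, and let $z$ be its nearest point in $\{\ell_\alpha=0\}$. The point $z$ lies in the ball and is fixed by $D$. Put $l=\dist(x,z)+\dist(y,z)$. By (W4),
\[
|\sigma|\ge l-2s_\alpha(w).
\]
For $0<\eps\le1$, let $x_\eps$ and $y_\eps$ lie at fraction $\eps$ of the way from $z$ to $x$ and to $y$. The $\mathrm{CAT}(0)$ inequality gives $\dist(x_\eps,y_\eps)\le2\eps\delta$. Also $s_\alpha(y_\eps)\le C\eps$, so (W4) gives $\dist(y_\eps,D^ny_\eps)\le Cn\eps^3$.

The path through $x$, $x_\eps$, $y_\eps$, $D^ny_\eps$, $D^ny$ shows that
\[
|\sigma|\le(1-\eps)l+2\eps\delta+Cn\eps^3 .
\]
Since $l-2\delta\ge\Delta$, the two bounds give $2s_\alpha(w)\ge\eps\Delta-Cn\eps^3$. Take $\eps$ to be a small multiple of $n^{-1/2}$.
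\end{proof}

\begin{proof}[Proof of the second half of Theorem \ref{thm:finite}]
Let $c_n$ be the geodesic from $x_0$ to $D^nx_0$. Its length is at most $2R$, and at least some $T_0>0$ independent of $n$.

Consider an orbit segment with endpoints within $\delta$ of those of $c_n$. Along it $\ell_\alpha$ is convex. By Lemma \ref{lem:depth}, the total variation of $\log s_\alpha$ is at most $\log n+C$. Now \eqref{eq:tv} and \eqref{eq:jac} give
\[
\int\Theta\le\log n+C,\qquad\int\tr U\le\tfrac52\log n+C .
\]
If $\frac52q+\lambda\le1$ and $\psi$ is bounded, we conclude that $\Phi_*(c_n)\ge-\log n-C$.

Take $K$ to be the projection of $x_0$, and choose $\delta$ and $\delta'$ as in the gluing data. By compactness of the unit sphere at $x_0$, there are vectors $u,w$ and a set $\mathcal N\subset\mathbb N$ with $\sum_{n\in\mathcal N}1/n=\infty$ such that, for $n\in\mathcal N$, the projection of $c_n$ runs from near $u$ to near $w$.

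Let $W_1=W_2=\{c_n:n\in\mathcal N,\ n\le N\}$. The labels are distinct, and the pair is $2R$-decodable. If $P(\ph)$ were finite, then $S(W_i)$ would tend to infinity with $N$. This contradicts Proposition \ref{prop:glue}.
\end{proof}

\subsection{Ruelle's inequality}\label{sec:ruelle}

By the ergodic decomposition, it suffices to consider an ergodic $\mu$ with $\chi(\mu)<\infty$. Corollary \ref{cor:tempered} allows us to take $Y$ from Lemma \ref{lem:pesin}, with $\eta$ and $\delta_0$ from Lemma \ref{lem:bowen}. Fix a small $\delta\le\delta_0$. Shrink $Y$ so that it has a lift with footpoints in a ball $B$ of radius $\delta/2$ about some $x_0\in\TT$. We may assume the translates of $B$ are disjoint. Choose $\tau\ge1$ with $f_\tau$ ergodic.

Let $(v,T)$ be an orbit segment from $Y$ to $Y$ with $T\ge1$ and label $g$. Along a geodesic from $x_0$ to a point of $gB$, the volume density in polar coordinates is $\det\mathcal J$. Here $\mathcal J$ is the Jacobi tensor with $\mathcal J(0)=0$ and $\mathcal J'(0)=I$.

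The operator $\mathcal J'\mathcal J^{-1}$ is a nonnegative solution of \eqref{eq:ric}, and its trace is $(\log\det\mathcal J)'$. By Lemma \ref{lem:bowen}, the density is at most $C\exp\int_0^T\tr U(f_tv)\,dt$. Computing the volume of $gB$ in polar coordinates therefore gives
\[
e^{-\int_0^T\tr U}\le C\int_{T^1_{x_0}\TT}\Leb\{t>0:\gamma_u(t)\in gB\}\,du .
\]
The times $t$ occurring on the right are within $2\delta$ of $T$. Multiply by $e^{-\eps T}$, take the supremum over segments with label $g$, and sum over $g$. Since the balls $gB$ are disjoint, the result is at most $C\int_0^\infty e^{-\eps t}\,dt<\infty$.

Now apply \eqref{eq:gibbs} with $G=-\int_0^{T_N}\tr U-\eps T_N$ and let $N\to\infty$. We obtain $h(\mu)\le\chi(\mu)+\eps$ for every $\eps>0$.

By (W5), it follows that $P(\ph^u)=0$ and that Liouville measure is an equilibrium state for $\ph^u$. The last assertion of Theorem \ref{thm:ruelle} is then a case of Theorem \ref{thm:unique}, which we prove next.

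\section{Uniqueness and full support}\label{sec:unique}

Let $\ph$ be as in Theorem \ref{thm:unique}, and write $P=P(\ph)$. Almost every ergodic component of an equilibrium state is an equilibrium state, so it suffices to consider ergodic ones. Since $q+\lambda>0$, Corollary \ref{cor:tempered} shows that each of these integrates $\Theta$.

\subsection{A uniform lower estimate}

\begin{lemma}\label{lem:katok}
Let $\mu$ be an ergodic equilibrium state, and let $f_\tau$ be ergodic for $\mu$, with $\tau\ge1$. Let $Y$ be a set of positive measure in a small ball. Let $\Sigma>0$.

For every sufficiently large integer $k$, and every $N_0$ sufficiently large in terms of $k$, the following holds with $n=kN_0$. There are $a\ge n$ and a finite set $W$ of orbit segments from $Y$ to $Y$, with distinct labels and with lengths in $[a,a+n]$, such that
\[
\sum_{(v,T)\in W}e^{\Phi(v,T)-PT}\ge\Sigma .
\]
\end{lemma}

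\begin{proof}
We use the notation of \S\ref{sec:induced}. Since the ball is small and $\tau\ge1$, the label $g$ of an $F$-orbit segment from $Y$ to $Y$ determines its length $T(g)$. Let $E(g)$ be the supremum of $e^{\Phi(v,T)-PT}$ over such segments with label $g$.

Fix $k$. By the $L^1$ ergodic theorem, for all large $N_0$ we have
\[
\int|T_N-N\bar T|\,dm\le N_0\qquad\text{for }N=jN_0,\ k\le j<2k .
\]
Apply \eqref{eq:gibbs} with $G=\Phi(v,T_N)-PT_N-|T_N-N\bar T|/N_0$. Because $\mu$ is an equilibrium state, \eqref{eq:abramov} shows that the left side is at least $-1$. Also $T_N\ge n$. Therefore
\[
\sum_{g:\ T(g)\ge n}E(g)\,e^{-|T(g)-jN_0\bar T|/N_0}\ge e^{-1}\qquad(k\le j<2k).
\]
We add these $k$ inequalities. Since $\bar T\ge1$, for $T\in[ln,(l+1)n)$ we have
\[
\sum_{j=k}^{2k-1}e^{-|T-jN_0\bar T|/N_0}\le4e^{-(l-2\bar T)^+}.
\]
Let $S_l$ be the sum of $E(g)$ over the labels with $T(g)\in[ln,(l+1)n)$. Then
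\[
\frac ke\le4\sum_{l\ge1}S_l\,e^{-(l-2\bar T)^+}\le4(2\bar T+2)\sup_lS_l .
\]
For large $k$, some $S_l$ exceeds $2\Sigma$. Choose finitely many of its labels, and for each one a segment nearly attaining $E(g)$.
\end{proof}

\subsection{Uniqueness}

Suppose $\mu_1\ne\mu_2$ are ergodic equilibrium states. Choose a compactly supported Lipschitz function $\zeta$ with
\[
\int\zeta\,d\mu_2-\int\zeta\,d\mu_1=1 .
\]
We choose the remaining constants in the following order.
\begin{enumerate}
\item Take a compact $K_0$ with $\mu_i(T^1K_0)>1/2$ for $i=1,2$. Take $\eta$ from Lemma \ref{lem:bowen} for $K_0$ and the functions $\psi-\lambda\Theta$ and $\zeta$.
\item Take $L$ and sets $Y_1,Y_2$ from Lemma \ref{lem:pesin}. Take $\delta_0$ and $Q$ from Lemma \ref{lem:bowen}.
\item Choose gluing data with $K=\{\vr\ge e^{-L}\}$, $T_0=1$ and $\delta\le\delta_0$. Choose $u_i=w_i$ so that the vectors of $Y_i$ near $u_i$ have positive measure, and replace $Y_i$ by this subset.
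\item Take $\tau\ge1$ such that $f_\tau$ is ergodic for both measures.
\end{enumerate}

Given $\Sigma$, Lemma \ref{lem:katok} provides families $W_1,W_2$ with a common value of $n$. By \eqref{eq:Phistar}, $S(W_i)\ge e^{-Q}\Sigma$. We claim that $(W_1,W_2)$ is $C_0$-decodable with $C_0$ independent of $\Sigma$. For large $\Sigma$, this contradicts Proposition \ref{prop:glue} and proves uniqueness.

Consider two words with the same length and the same product $g$ that agree before some position. Their segments in that position belong to the same $W_i$ and have lengths $T\le T'$. Note that $T'-T\le n$. Along $\sigma_g$, both segments begin at the same time $t_0$, up to a bounded error. If the position is the last one, both also end a bounded time before the end of $\sigma_g$, and we are done.

Otherwise, let $C$ be a constant exceeding the lengths of the connectors by a fixed amount, and put
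\[
I=[t_0+T+C,\ t_0+T'-C].
\]
We may assume $I$ is nonempty.

During $I$, the geodesic $\sigma_g$ follows the $W_i$-segment of the second word, and $I$ ends a bounded time before that segment does. It also follows the next segment of the first word. Indeed, that segment belongs to $W_{3-i}$, begins a bounded time before $I$, and has length at least $n$.

So, up to bounded errors, $I$ is a final interval of a segment from $Y_i$ to $Y_i$ and an initial interval of a segment from $Y_{3-i}$ to $Y_{3-i}$. Lemma \ref{lem:bowen} and \eqref{eq:typical} give
\[
\Big|\int_I\zeta(\sigma_g')-|I|\int\zeta\,d\mu_j\Big|\le\frac{|I|}4+C'\qquad(j=1,2),
\]
with $C'$ independent of $\Sigma$. Subtracting gives $|I|\le|I|/2+2C'$. Hence $T'-T\le2C+4C'$, which proves the claim.

\subsection{Full support}

Suppose the equilibrium state $\mu$ is not fully supported. Choose a short geodesic segment $c_*$ whose tangent vectors stay at positive distance from $\supp\mu$. Repeat the construction above with $\mu_1=\mu$ and $W_2=\{c_*\}$. Enlarge $K$ to contain $c_*$, and take $T_0=|c_*|\le1$.

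Take $\delta$ so small that no geodesic can follow a lift of $c_*$ within $\delta$ while also following a geodesic of $\supp\mu$ within $Q\delta$.

Suppose two words first differ at segments of $W_1$ with lengths $T\le T'$, and have the same length and product $g$. If $T'-T$ exceeds a fixed constant, then $\sigma_g$ follows the next copy of $c_*$ in the first word while it is still following the longer segment. This is impossible, so the pair is decodable with a constant independent of $\Sigma$.

Since $S(W_2)>0$ is fixed and $S(W_1)\ge e^{-Q}\Sigma$, we again contradict Proposition \ref{prop:glue}. This completes the proofs of Theorems \ref{thm:unique} and \ref{thm:ruelle}.

\section{Existence of equilibrium states}\label{sec:exist}

The bounds on $P_\infty$ in Theorem \ref{thm:exist} were proved in \S\ref{sec:upper}. Assume Conditions \ref{cond:pot} and \ref{cond:spr}, and write $P=P(\ph)$. Fix $p<P$, $\eps>0$ and a compact $K$ such that $Z_B^K(\ph-p+\eps\Theta)<\infty$ for all compact $B$.

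Choose ergodic measures $\mu_n$ with
\[
p<P_n:=h(\mu_n)+\int\ph\,d\mu_n\to P .
\]
By Corollary \ref{cor:upper}, $\mu_n$-almost every orbit meets $K$. After passing to a subsequence, $\mu_n$ converges vaguely on $T^1M$ to a measure $\mu$ of mass at most $1$.

\subsection{The limit measure}

Let $K'$ be a compact neighborhood of $K$ such that $Y=T^1K'$ has $\mu$-null boundary. Choose a lift of $Y$, over a compact set $B$, that is continuous off a closed $\mu$-null set. Choose $\tau$ so small that $K'$ contains the $2\tau$-neighborhood of $K$ and the closed $\tau$-neighborhood of $B$ is compact in $\TT$. Then $\mu_n$-almost every orbit of $F=f_\tau$ meets $Y$.

Define $T_N$ and $\xi_N$ as in \S\ref{sec:induced}, and put
\[
\Psi_N=\Phi(v,T_N)-PT_N,\qquad\Theta_1=\int_0^{T_1}\Theta(f_tv)\,dt .
\]
A first return with $T_1\ge2\tau$ avoids $K$. The returns with $T_1=\tau$ stay over a compact set and have finitely many labels. Hence
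\begin{equation}\label{eq:summable}
\sum_{w\in\xi_1}\sup_w\exp\big(\Psi_1+(P-p)T_1+\eps\Theta_1\big)<\infty .
\end{equation}

Let $m_n$ be the normalized restriction of $\mu_n$ to $Y$, and put $\bar T_n=\tau/\mu_n(Y)$. By \eqref{eq:abramov}, \eqref{eq:gibbs} and \eqref{eq:summable},
\[
\bar T_n\Big(P_n-p+\eps\int\Theta\,d\mu_n\Big)\le C .
\]
So $\bar T_n$ and $\int\Theta\,d\mu_n$ are bounded. It follows that $\mu(Y)>0$ and $\int\Theta\,d\mu<\infty$.

As a vague limit of invariant measures, $\mu$ is invariant under the local flow on $T^1M$. So for $\mu$-a.e.\ $v$, the integral of $\Theta$ is finite over the part of the orbit during $[-1,1]$ that is defined. A geodesic that leaves $M$ in finite time has $\vr\to0$, and hence $\int\Theta=\infty$. Thus almost every geodesic is defined on $[-1,1]$, and by iteration $\mu$ is carried by $X$.

Let $m$ be the normalized restriction of $\mu$ to $Y$. Then $m_n\to m$ weakly. By Kac's formula, $T_1$ and $\Theta_1$ are $m$-integrable. Apply \eqref{eq:gibbs} with $G=-2\Theta_1-p'T_1$, where $p'$ is given by Proposition \ref{prop:count} for $\theta=2$. This shows that $H_m(\xi_1)<\infty$.

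\subsection{Upper semicontinuity}

Fix $N$, and let $\eta_N=\bigvee_{j=0}^{N-1}F_Y^{-j}\xi_1$. This partition refines $\xi_N$. By Lemma \ref{lem:entropy} and \eqref{eq:abramov},
\begin{equation}\label{eq:usc}
N\bar T_n(P_n-P)\le\sum_{w\in\eta_N}\Big(-m_n(w)\log m_n(w)+\int_w\Psi_N\,dm_n\Big).
\end{equation}
The left side tends to $0$.

For $m$-a.e.\ $v$, the $F$-orbit of $v$ returns to $Y$ infinitely often and avoids both $\partial Y$ and the discontinuities of the lift. So the first $N$ return times and labels are locally constant near $v$. This gives $m_n(w)\to m(w)$ for each $w\in\eta_N$.

Since $\ph$ is upper semicontinuous and $\Psi_N$ is bounded above on $w$, it also gives
\[
\limsup_n\int_w\Psi_N\,dm_n\le\int_w\Psi_N\,dm .
\]

The term indexed by $w$ in \eqref{eq:usc} is at most $\sup_we^{\Psi_N}$, because $x\log(y/x)\le y$. These bounds are summable over $w$ by \eqref{eq:summable}. Fatou's lemma now yields
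\[
0\le H_m(\eta_N)+N\int\Psi_1\,dm .
\]
In particular $\int\Psi_1\,dm>-\infty$. Dividing by $N$ and letting $N\to\infty$ gives
\[
h_m(F_Y)+\int\Psi_1\,dm\ge0 .
\]

Let $\mu'$ be the normalized restriction of $\mu$ to $\bigcup_jF^jY$. By the formulas of Kac and Abramov,
\[
h_{\mu'}(F)+\int\Phi(v,\tau)\,d\mu'\ge\tau P .
\]
The measure $\nu=\tau^{-1}\int_0^\tau(f_t)_*\mu'\,dt$ belongs to $\MM$. It satisfies $\tau h(\nu)=h_{\mu'}(F)$ and $\tau\int\ph\,d\nu=\int\Phi(v,\tau)\,d\mu'>-\infty$. Hence $\nu$ is an equilibrium state, and Theorem \ref{thm:exist} is proved.

\subsection{Proof of Corollary \ref{cor:examples}}

Closed geodesics exist \cite{BMM1}, so $P(\ph)>-\infty$ for every potential satisfying Condition \ref{cond:pot}. By Theorems \ref{thm:finite}--\ref{thm:exist}, it suffices to check that $P_\infty(\ph)<P(\ph)$ in each case.

In (1) and (2), Theorem \ref{thm:exist} gives $P_\infty(\ph)=-\infty$. In (3), the bound \eqref{eq:Pinf} does not depend on $N$, while testing with Liouville measure shows that $P(\ph)\to\infty$ as $N\to\infty$.

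In (4), write $-\sys^{-a}=-2\Theta+\psi$. We have $\Theta\le C/\vr$, and $\sys^{-a}$ is comparable to $\vr^{-2a}$ with $2a>1$. So $\psi$ is tame and tends to $-\infty$ at the boundary. Thus \eqref{eq:Pinf} applies with $q=0$ and $\lambda=2$, and gives $P_\infty(\ph)=-\infty$. \qed

\end{document}
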